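# Negative fibres and the ample cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smith proved that the sphere in the moduli space of stable curves defined by a Lefschetz fibration pairs positively with the Weil–Petersson class $12\lambda-\delta$. We replace this class by $11\lambda-\delta$, and allow two of the fibres to contain arbitrarily many negative critical points, at the price of a weak inequality. In this form the result is optimal in both respects. A class $a\lambda-b\delta$ is non-negative on all such spheres if and only if it is nef, and three negative fibres cannot be allowed. The proof compares $2$–adic valuations of Donaldson invariants, using cobordisms which carry two different Lefschetz fibrations.

## 1 Statement of Results

Throughout, $\Sigma$ is a closed oriented surface of genus $g\geq 3$, and all vanishing cycles are essential. An *achiral* Lefschetz fibration $f\colon X\to S^2$ with fibre $\Sigma$ may have critical points of either orientation, and several may lie in one fibre. We call a fibre *negative* if it contains a negative critical point.

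Such a fibration defines a sphere in $\overline M_g$. Write $\lambda(f)$ and $\delta(f)$ for its pairings with the Hodge class and the total boundary class. Thus $\delta(f)$ is the number of positive critical points minus the number of negative ones.

For a non-trivial fibration with no negative fibres, Smith [Sm] proved that $\sigma(X)=4\lambda(f)-\delta(f)$ and that $12\lambda(f)-\delta(f)>0$. He stressed that the inequality depends on the local positivity of the intersections with the boundary. Stipsicz [St] and Li [L] raised the lower bound to $4g-4$, and to $6g-6$ when $X$ is not rational or ruled. These bounds keep the coefficient $12$. On the other hand, Cornalba and Harris [CH] showed that $a\lambda-b\delta$ is ample exactly when $a>11b>0$. We determine how much local positivity is needed for this whole range of classes.

**1.1 Theorem.** *If $f$ has at most two negative fibres, then*
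$$\lambda(f)\geq 0\qquad\text{and}\qquad 11\lambda(f)\geq\delta(f).$$

There is no restriction on the number or the topological types of the nodes in the negative fibres. The theorem is sharp, and describes the Cornalba–Harris cone in purely topological terms.

**1.2 Theorem.** *A class $a\lambda-b\delta$ is nef on $\overline M_g$ if and only if it is non-negative on every achiral fibration with at most two negative fibres. An ample class of this form is positive on such a fibration unless $\lambda(f)=\delta(f)=0$. There is a fibration with three negative fibres on which every ample class of this form is negative.*

We also obtain two consequences for positive fibrations.

**1.3 Corollary.**

- *Let $M_1,M_2$ each be a product of right-handed twists about disjoint curves. Among all Lefschetz fibrations over the disc with total monodromy $M_1M_2$, the one given by this factorisation minimises $7\chi+11\sigma$.*
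- *A non-trivial Lefschetz fibration over the sphere satisfies $11\lambda(f)>\delta(f)$.*

The combination $7\chi+11\sigma$ is the one in Witten's conjectural formula for the Donaldson series [W]. When there are no negative fibres, an inequality of this kind is predicted by the superconformal simple type conjecture of Mariño, Moore and Peradze [MMP], which Feehan and Leness [FL] derive from the $SO(3)$–monopole cobordism formula. We use neither conjecture. The main difficulty lies in the negative fibres, and is dealt with in section five.

For fibrations with no negative fibres I do not know whether $11$ is the best constant. This is discussed at the end.

## 2 Recalling words and spheres

A *word* $A$ is a finite sequence of right-handed Dehn twists, and $|A|$ is its length. It defines a Lefschetz fibration $P(A)$ over the disc, with fibre $F$ and signature $\sigma(A)$. A *relation* is a word with trivial product in the mapping class group $\Gamma_g$. It defines a closed Lefschetz fibration $X(A)$, and concatenation of relations is fibre sum.

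Hurwitz moves do not change these manifolds. If $A$ is a subsequence of $A'$, Hurwitz moves bring $A$ unchanged to the front, so $P(A)\subset P(A')$.

Let $c_1,\dots,c_{2g+1}$ be a chain of curves, and put
$$E=(t_{c_1}\cdots t_{c_{2g}}\,t_{c_{2g+1}}^2\,t_{c_{2g}}\cdots t_{c_1})^4 .$$
This is a relation with $\lambda=2g$ and $\delta=16g+8$. Its total space is the elliptic surface $E(g+1)$, whose elliptic fibre $T$ satisfies $T\cdot F=2$ (see [GS]). Every non-separating twist is the first letter of a conjugate of $E$. Hence every mapping class is the product of some word.

For a relation $A$ put
$$\varepsilon(A)=11\lambda(A)-|A|.$$
If words $A,A'$ have the same product, choose $B$ so that $AB$ and $A'B$ are relations, and set
$$\lambda(A,A')=\lambda(AB)-\lambda(A'B),\qquad \delta(A,A')=|A|-|A'|,$$
$$\varepsilon(A,A')=11\lambda(A,A')-\delta(A,A').$$
By Smith's signature formula and Novikov additivity,
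$$4\lambda(A,A')=\bigl(\sigma(A)+|A|\bigr)-\bigl(\sigma(A')+|A'|\bigr), \tag{2.1}$$
so $B$ plays no role. These numbers are the invariants of the achiral fibration with monodromy $A(A')^{-1}$, since its sphere is homologous to the difference of the spheres of $AB$ and $A'B$.

Two standard examples will be used. If $u,v$ meet once and $s$ bounds their neighbourhood, the chain relation gives
$$A=(t_ut_v)^6,\quad A'=t_s:\qquad(\lambda,\delta,\varepsilon)=(1,11,0). \tag{2.2}$$
The lantern relation gives
$$A=t_xt_yt_z,\quad A'=t_{d_1}t_{d_2}t_{d_3}t_{d_4}:\qquad(\lambda,\delta,\varepsilon)=(0,-1,1). \tag{2.3}$$

Now let $f$ have at most two negative fibres. Move the positive critical points into separate new fibres, and list the negative fibres last. The monodromy then says that a word $V$ has the same product as $M_1M_2$, where each $M_i$ is a possibly empty word of twists about disjoint curves. The invariants of $f$ are those of the pair $(V,M_1M_2)$.

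**2.1 Lemma.** *For each $r\geq1$ there is a word $V_r$ with the same product as $M_1^rM_2^r$, such that the invariants of $(V_r,M_1^rM_2^r)$ are $r$ times those of $f$.*

*Proof.* Substitute $V$ for the central $M_1M_2$, and move its letters to the front by Hurwitz moves which leave the other letters unchanged. This leaves a conjugate of $V$ followed by $M_1^{r-1}M_2^{r-1}$. Repeat. ∎

**2.2 Lemma.** $\lambda(f)\geq0$.

*Proof.* Attaching a $2$–handle changes the signature by at most one, so $\sigma(V_r)+|V_r|\geq0$. Let $N=M_1^rM_2^r$, and let $k$ be the number of distinct curves in $M_1$ plus the number in $M_2$. Parallel vanishing cycles give chains of $(-2)$–spheres in $P(N)$, spanning a negative definite subspace of dimension $|N|-k$. Since $b_2(P(N))\leq|N|+1$, we have $\sigma(N)+|N|\leq 2k+1$. By (2.1), $4r\lambda(f)\geq-2k-1$ for every $r$. ∎

**A sketch of the proof that $11\lambda\geq\delta$.**

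1. For a suitable relation $A$, the leading Donaldson coefficient of $X(A)$ is $\pm2^{\varepsilon(A)}$ times a constant depending only on $g$.
2. A fibred $3$–manifold has a distinguished line in its instanton homology. It follows that changing the word on a Lefschetz piece of an arbitrary $4$–manifold multiplies the leading coefficient by a known power of $2$.
3. Leading coefficients have bounded denominators. So it suffices to embed $P(M_1^rM_2^r)$ in a manifold whose leading coefficient has $2$–adic valuation $o(r)$.
4. One cobordism can carry two Lefschetz fibrations, with separating vanishing cycles for one and non-separating ones for the other. This converts $t_u^r$ into $t_s^r$ at bounded cost.
5. By (2.2), $t_s^r$ yields $t_u^{6r}$ at bounded cost. Iterating, we embed $t_u^r$ with valuation $O(\log r)$.

The iteration in the last step is modelled on the repeated substitutions of Çengel and Korkmaz [CK]. The manifolds we obtain are fibred only piece by piece.

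## 3 The leading Donaldson coefficient

Let $D_X^w$ be the Donaldson invariant associated to $w\in H^2(X;\mathbb Z)$. If $X$ is simply connected, of simple type, and has $b^+>1$, the structure theorem [KM1] reads
$$\mathbf D^w_X(h):=D_X^w\bigl((1+\tfrac12\mathrm{pt})e^h\bigr)=e^{h\cdot h/2}\sum_\kappa(-1)^{(w^2+\kappa\cdot w)/2}\beta_\kappa\,e^{\kappa\cdot h}. \tag{3.1}$$
The sum is over finitely many characteristic classes, the basic classes, and the $\beta_\kappa$ are non-zero rational numbers.

Call a relation *large* if, after Hurwitz moves, it contains a conjugate of $E$ as a consecutive block. For large $A$ the manifold $P(A)$ is simply connected. Hence $X(A)$ is simply connected and $F$ is primitive. Also $b^+>1$. Finally $X(A)$ has simple type, because $E(g+1)$ contains a genus two surface of square two disjoint from $F$ ([Si, Lemma 4.6] and [KM1, Theorem 8.1]).

A basic class is *leading* if $\kappa\cdot F=2g-2$. Write $L_X(h)$ for the part of the sum in (3.1) coming from leading classes, with $w\cdot F$ odd. We use three facts about large relations.

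**(D1)** (Sivek [Si, Proposition 3.2]) A leading class differs from the canonical class $K$ by a linear combination of $F$ and components of reducible fibres.

**(D2)** (Muñoz [Mu, Theorem 9]) Let $X$ be the fibre sum of $X_1$ and $X_2$, with compatible classes $w$. Let $h\in H_2(X)$ be assembled from $h_i\in H_2(X_i)$, where $h_1\cdot F=h_2\cdot F$ and $h^2=h_1^2+h_2^2$. Then
$$L_X(h)=\pm2^{7g-9}\,e^{2h\cdot F}L_{X_1}(h_1)L_{X_2}(h_2).$$
(Muñoz's formula is for the whole series. Replacing $h$ by $h+tF$ isolates the leading part.)

**(D3)** Suppose $X$ is obtained from $X'$ by substituting $t_xt_yt_z$ for $t_{d_1}\cdots t_{d_4}$, where the $d_i$ are non-separating. Then the leading classes of $X$ and $X'$ correspond bijectively by restriction, and the coefficients of $X$ are twice those of $X'$, up to an overall sign.

To see (D3), recall that the substitution is the rational blowdown of a $(-4)$–sphere $S$, with $K\cdot S=2$ [EG]. Fintushel and Stern [FS] show that
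$$\mathbf D^0_X=\mathbf D^0_{X'}-\mathbf D^S_{X'}\quad\text{on}\quad S^\perp=H_2(X;\mathbb R).$$
The sphere $S$ is disjoint from a regular fibre and from all reducible fibres. By (D1), every leading class of $X'$ therefore has $\kappa\cdot S=2$. These classes stay distinct on $S^\perp$, and by (3.1) each coefficient is multiplied by $1-(-1)^{(-4+2)/2}=2$.

The next statement is an instance of Witten's formula. Non-vanishing of the leading term is due to Kronheimer–Mrowka and to Sivek (see [Si]). We need the exact value.

**3.1 Proposition.** *If $A$ is a large relation, then $X(A)$ has exactly one leading class, and its coefficient is $\pm2^{\varepsilon(A)-7g+9}$.*

*Proof.* Suppose first that all the letters of $A$ are non-separating. By (D1) the leading classes have the form $K-2jF$ with $j\in\mathbb Z$. Put
$$p_A(\zeta)=2^{7g-9-\varepsilon(A)}\sum_j\beta_{K-2jF}\,\zeta^j,$$
and write $\doteq$ for equality up to a factor $\pm\zeta^n$. We must show that $p_A\doteq1$.

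- By (D2), $p_{AA'}\doteq p_Ap_{A'}$. The signs in (3.1) merely replace $\zeta$ by $-\zeta$ in all three polynomials.
- By (D3) and (2.3), $p_A$ is unchanged by a lantern substitution, in either direction, whose seven curves are non-separating.
- The Donaldson series of $E(g+1)$ is $e^{h\cdot h/2}\sinh^{g-1}(T\cdot h)$ (see [FS]), with leading coefficient $2^{1-g}$. Since $\varepsilon(E)=6g-8$, we have $p_E\doteq1$. The same holds for every conjugate of $E$.

We now show that these rules determine $p_A$. The argument follows ideas of Gervais [G] and Auroux [A].

Let $\mathcal M$ be the monoid generated by the non-separating twists, subject to Hurwitz moves and to the lantern substitutions just described. Let $G$ be the group with the same presentation. Hurwitz moves give $UU'=U(U')\,U$ in $\mathcal M$, where $U(U')$ is the image of the word $U'$ under the mapping class of $U$. So any two elements have common multiples on both sides.

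It follows that the condition "$UC=U'C$ for some $C$" is a congruence on $\mathcal M$. The quotient is right cancellative. It is also left cancellative, by the same identity and the action of $\Gamma_g$ on $\mathcal M$. By Ore's theorem it embeds in $G$. Thus two words equal in $G$ become equal in $\mathcal M$ after multiplication on the right by a common word.

The surjection $G\to\Gamma_g$ has central kernel, since $Ut_cU^{-1}=t_{U(c)}$ in $G$. The group $G$ is perfect, because its generators are all conjugate and, as $g\geq3$, a lantern equates four of them with three. The kernel is therefore a quotient of $H_2(\Gamma_g;\mathbb Z)$, which has rank one [H, KS]. The element $E$ has infinite order in it, since the defining moves preserve $\lambda$.

Hence there are $k>0$, $l,l'\geq0$ and a word $C$ such that
$$A^kE^lC=E^{l'}C\quad\text{in }\mathcal M.$$
By lengthening $C$ on the right, we may assume that it is Hurwitz equivalent to a product of conjugates of $E$. Append one more $E$, so that every intermediate relation is large. The three rules give $p_A^k\doteq1$, and so $p_A\doteq1$.

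For the general case we induct on the number of separating letters. Let $t_z$ be one of them. There is a lantern containing $z$ whose other six curves $x,y,d_1,\dots,d_4$ are non-separating. Let $E_x,E_y$ be conjugates of $E$ beginning with $t_x,t_y$. After Hurwitz moves, $AE_xE_y$ contains the block $t_xt_yt_z$, as well as the block that makes $A$ large.

Replacing $t_xt_yt_z$ by $t_{d_1}\cdots t_{d_4}$ lowers the number of separating letters. By induction and (D3), the proposition holds for $AE_xE_y$. It also holds for $E_xE_y$. By (D2) it holds for $A$. ∎

## 4 Floer lines and valuations

Let $Y$ be a closed oriented $3$–manifold, and let $w$ be a line bundle with odd degree on a connected surface $R\subset Y$ of genus $g$. The instanton homology $I_*(Y)_w$ is a finite dimensional complex vector space, defined over $\mathbb Q$. It carries commuting operators $\mu(\mathrm{pt})$ and $\mu(h)$, the latter linear in $h\in H_2(Y)$. We recall three facts from [D] and [KM2, §7].

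**(F1)** If $X=Z\cup_YZ'$ has $b^+>1$, then $D^w_X$ is computed by pairing relative invariants of $Z$ and $Z'$, up to sign and a universal constant. Classes coming from $Y$ act through the operators $\mu$.

**(F2)** The eigenvalues of $\mu(R)$ have modulus at most $2g-2$.

**(F3)** If $Y$ fibres over the circle with fibre $R$, then the simultaneous generalised eigenspace $I_*(Y|R)_w$ of $(\mu(R),\mu(\mathrm{pt}))$ for the eigenvalues $(2g-2,2)$ is a line.

From now on closed $4$–manifolds are connected and oriented, with $b_1=0$ and $b^+>1$. They need not be symplectic or of simple type.

Let $R\subset X$ be a genus $g$ surface of square zero, with $w\cdot R$ odd. Apply (F1) to the boundary $S^1\times R$ of a neighbourhood of $R$. It shows that the functional $p\mapsto D^w_X(p(R,\mathrm{pt}))$, on polynomials in two variables, factors through a finite dimensional algebra depending only on $g$. Let $\pi_g$ be a rational polynomial representing the idempotent of this algebra at the point $(2g-2,2)$. Define
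$$\ell(X,R,w)=2D_X^w\bigl(\pi_g(R,\mathrm{pt})\bigr)\in\mathbb Q .$$

If $R$ lies in a separating $3$–manifold $Y$, then $\ell$ is computed by inserting the projection to $I_*(Y|R)_w$ in the pairing of (F1). For a large relation $A$, equation (3.1) and Proposition 3.1 give
$$\ell(X(A),F,w)=\pm2^{\varepsilon(A)-7g+9}\quad\text{for every $w$ odd on $F$}. \tag{4.1}$$

Write $\operatorname{ord}$ for the $2$–adic valuation, with $\operatorname{ord}0=\infty$. The letter $C$ will denote constants depending only on the genus.

**4.1 Lemma.** $\operatorname{ord}\ell(X,R,w)\geq-C$.

*Proof.* The classes $4\mu(R)$ and $4\mu(\mathrm{pt})$ are integral. So $4^{i+j+1}D_X^w(R^i\mathrm{pt}^j)$ is a signed count of points; the extra factor allows for the blow-up used in the definition [KM1]. The polynomial $\pi_g$ does not depend on $X$. ∎

**4.2 Lemma.** *Let $Y$ be fibred with fibre $R$, and let $X_{ij}=Z_i\cup_YZ'_j$ for $i,j\in\{1,2\}$. Suppose the four pieces carry line bundles extending one line bundle on $Y$, of odd degree on $R$. Then*
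$$\ell(X_{11})\,\ell(X_{22})=\pm\,\ell(X_{12})\,\ell(X_{21}).$$

*Proof.* By (F1) and (F3), $\pm\ell(X_{ij})$ is the value of a linear form determined by $Z'_j$ on a vector determined by $Z_i$, in a space of dimension one. ∎

**4.3 Definition.** For a word $A$ in genus $g$, let $\nu_g(A)$ be the infimum of $\operatorname{ord}\ell(X,F,w)$ over all closed $X$ containing $P(A)$, with its orientation, and all $w$ odd on $F$.

By Lemma 4.1 and (4.1), $-C\leq\nu_g(A)<\infty$. Clearly $\nu_g$ is invariant under Hurwitz moves and conjugation, and does not increase on passing to a subsequence.

**4.4 Lemma.**

1. *If $A$ and $A'$ have the same product, then $\nu_g(A')\leq\nu_g(A)+\varepsilon(A',A)+C$.*
2. *For any two words, $\nu_g(AA')\leq\nu_g(A)+\nu_g(A')+C$.*

*Proof.* (1) Let $X=P(A)\cup_YZ$, and put $X^\sharp=P(EA')\cup_YZ$. This manifold contains $P(A')$. It has $b^+>1$, and its first homology is a quotient of that of $X$.

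Choose a word $B$ containing the block $E$ such that $AB$ is a relation. Both $P(EA')$ and $P(B)$ are simply connected, so $w|_Y$ extends over each of them. Choose any extensions. Apply Lemma 4.2 to the manifolds $X$, $X^\sharp$, $X(AB)$ and $X(EA'B)$. By (4.1),
$$\ell(X^\sharp)=\pm2^{\varepsilon(E)+\varepsilon(A',A)}\,\ell(X). \tag{4.2}$$

(2) Suppose $P(A)\subset X$ and $P(A')\subset X'$, with classes $w,w'$. Multiplying these classes by odd integers changes $\ell$ by at most a sign, so we may assume that they have the same degree on the fibre.

Form the fibre sum $X\#_FX'$ along regular fibres in collars of the two pieces, matching the reference copies of $\Sigma$. It contains $P(AA')$, and again has $b_1=0$ and $b^+>1$. Lemma 4.2, applied along $S^1\times\Sigma$, gives
$$\ell(X\#_FX')\,\ell\bigl(X(EE)\bigr)=\pm\,\ell\bigl(X\#_FX(E)\bigr)\,\ell\bigl(X(E)\#_FX'\bigr).$$
Now use (4.1), and (4.2) with both words empty. ∎

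## 5 Changing the fibration

The next proposition says that, up to a bounded error, $\nu_g$ does not see the topological type of a cluster of parallel vanishing cycles.

**5.1 Proposition.** *For any two essential curves $\gamma,\eta\subset\Sigma$ and every $r\geq1$,*
$$\nu_g(t_\gamma^r)\leq\nu_g(t_\eta^r)+C.$$

*Proof.* Put $g'=3g-2$. All non-separating curves $\gamma'$ in genus $g'$ are equivalent, so $\nu_{g'}(t_{\gamma'}^r)$ does not depend on the choice of $\gamma'$. It is enough to show, for every essential $\gamma$, that
$$\nu_{g'}(t_{\gamma'}^r)\leq\nu_g(t_\gamma^r)\leq\nu_{g'}(t_{\gamma'}^r)+C. \tag{5.1}$$

*Two fibrations of one $3$–manifold.* Choose a smooth map $\xi\colon\Sigma\to S^1=\mathbb R/\mathbb Z$ which vanishes near $\gamma$, and whose restriction to each component of $\Sigma\setminus\gamma$ is onto on first homology. This is possible because each component has positive genus. The manifold $Y=S^1\times\Sigma$ has two fibrations over the circle,
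$$f_0(\theta,p)=\theta,\qquad f_1(\theta,p)=3\theta+2\xi(p).$$

A fibre $R$ of $f_0$ is a copy of $\Sigma$. A fibre $R'$ of $f_1$ is a connected triple cover of $\Sigma$, and so has genus $g'$. If $\tau$ is Poincaré dual to $d\xi$, then
$$[R']=3[R]+2\tau .$$
In particular a line bundle is odd on $R$ exactly when it is odd on $R'$.

The curve $\gamma$ has three lifts to $R'$, and each component of $\Sigma\setminus\gamma$ has connected preimage. Hence each lift $\gamma'$ is non-separating, *whether or not $\gamma$ separates $\Sigma$*.

*The two Floer lines agree.* Let $w$ be odd on $R$. The operator $\mu(\tau)$ acts on the line $I_*(Y|R)_w$ by a scalar $\vartheta$. The classes $[R]\pm2\tau$ are represented by the graphs $\theta=\mp2\xi(p)$. These have genus $g$, and $w$ is odd on them. By (F2),
$$|2g-2\pm2\vartheta|\leq2g-2$$
for both signs, so $\vartheta=0$.

Thus $\mu(R')$ acts on this line by $6g-6=2g'-2$, and (F3) gives $I_*(Y|R)_w=I_*(Y|R')_w$. The two spectral projections commute and have the same image, so they are equal. Therefore
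$$\ell(X,R,w)=\ell(X,R',w) \tag{5.2}$$
whenever $Y$ is a separating hypersurface of $X$.

*Two fibrations of one cobordism.* Choose distinct $\theta_1,\dots,\theta_r$ close to $0$. Let $H_r$ be obtained from $[0,1]\times Y$ by attaching $2$–handles along the curves $\{\theta_i\}\times\gamma$, with framing $-1$ relative to the fibres of $f_0$.

Near these curves the fibres of $f_0$ and $f_1$ coincide. So $H_r$ is a Lefschetz fibration over an annulus in two ways. One has fibre $R$ and $r$ vanishing cycles $\gamma$. The other has fibre $R'$ and $r$ vanishing cycles $\gamma'$. Restricting each fibration to a disc around its critical values, we see that $H_r$ contains both $P(t_\gamma^r)$ and $P(t_{\gamma'}^r)$.

*The inequalities.* If $X$ contains $P(t_\gamma^r)=(D^2\times\Sigma)\cup_YH_r$, then it contains $P(t^r_{\gamma'})$. By (5.2) this proves the first inequality in (5.1).

For the second, choose a genus $g'$ word $B_+$ such that $\partial P(B_+)$ is $Y$ with the fibration $f_1$ and reference fibre $R'$. Choose $B_-$ so that $B_-B_+$ is a relation. Neither word depends on $r$. By Lemma 4.4(1) in genus $g'$,
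$$\nu_{g'}(B_+t_{\gamma'}^r)\leq\nu_{g'}(B_-B_+t^r_{\gamma'})\leq\nu_{g'}(t^r_{\gamma'})+C.$$
Any manifold containing $P(B_+t_{\gamma'}^r)=P(B_+)\cup_YH_r$ also contains $P(t^r_\gamma)$. By (5.2), $\nu_g(t_\gamma^r)\leq\nu_{g'}(B_+t^r_{\gamma'})$.

There are finitely many topological types of $\gamma$, so the constant depends only on $g$. ∎

**5.2 Proposition.** *For every essential curve $\gamma$, we have $\nu_g(t_\gamma^r)\leq C(1+\log r)$.*

*Proof.* Take $u,v,s$ as in (2.2). The word $t_u^{6r}$ is a subsequence of $(t_ut_v)^{6r}$, and
$$\varepsilon\bigl((t_ut_v)^{6r},t_s^r\bigr)=0.$$
Lemma 4.4(1) and Proposition 5.1 therefore give
$$\nu_g(t_u^{6r})\leq\nu_g(t_s^r)+C\leq\nu_g(t_u^r)+2C.$$
So $\nu_g(t_u^{6^k})$ grows at most linearly in $k$. Since $\nu_g(t_u^r)$ is non-decreasing in $r$, the claim holds for $u$. Proposition 5.1 extends it to every $\gamma$. ∎

*Proof of Theorem 1.1.* The first inequality is Lemma 2.2.

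For the second, note that after commuting disjoint twists, $M_1^rM_2^r$ is a product of a fixed number of words $t_\gamma^{nr}$. By Lemma 4.4(2) and Proposition 5.2,
$$\nu_g(M_1^rM_2^r)=O(\log r).$$
Let $V_r$ be as in Lemma 2.1. Lemmas 4.1 and 4.4(1) give
$$-C\leq\nu_g(V_r)\leq r\bigl(11\lambda(f)-\delta(f)\bigr)+O(\log r).$$
Divide by $r$ and let $r\to\infty$. ∎

## 6 Applications

*Proof of Theorem 1.2.* Write
$$a\lambda-b\delta=(a-11b)\,\lambda+b\,(11\lambda-\delta).$$
By [CH], the class is nef exactly when both coefficients on the right are non-negative, and ample exactly when both are positive. Theorem 1.1 gives the two positivity statements.

Conversely, (2.2) and (2.3) each define an achiral fibration with a single negative fibre. Non-negativity on the first means $a\geq11b$, and on the second it means $b\geq0$.

Finally, the identity
$$t_{d_1}t_{d_2}t_{d_3}t_{d_4}\,t_z^{-1}t_y^{-1}t_x^{-1}=1$$
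defines a fibration with three negative fibres and $(\lambda,\delta)=(0,1)$. The class $a\lambda-b\delta$ takes the value $-b$ on it. ∎

*Proof of Corollary 1.3.* Let $V$ be a word with the same product as $M_1M_2$. By (2.1),
$$4\varepsilon(V,M_1M_2)=\bigl(7|V|+11\sigma(V)\bigr)-\bigl(7|M_1M_2|+11\sigma(M_1M_2)\bigr).$$
The left side is non-negative by Theorem 1.1. Since $\chi(P(A))=2-2g+|A|$, this is the first statement.

A non-trivial Lefschetz fibration over the sphere has a non-separating vanishing cycle $x$ [Sm]. Replace $t_x$ by $t_{d_1}\cdots t_{d_4}t_z^{-1}t_y^{-1}$. This creates two negative fibres, preserves $\lambda$ and raises $\delta$ by one. Theorem 1.1 gives $11\lambda\geq\delta+1$ for the original fibration. ∎

Two questions remain open here.

The first is the best constant when there are no negative fibres. Monden [Mo] showed that such fibrations can violate the slope inequality of algebraic geometry. Çengel and Korkmaz [CK] constructed examples in each genus $g\geq3$ with $\delta/\lambda$ arbitrarily close to $10$. So the supremum of $\delta/\lambda$ lies between $10$ and $11$, and Baykur and Hamada expect it to be $10$ (see [CK]). I have not been able to decide this. Example (2.2) shows that any bound below $11$ fails as soon as one negative fibre is allowed.

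The second concerns nef classes outside the plane spanned by $\lambda$ and $\delta$, which Theorem 1.2 does not treat. Write $\delta_0,\delta_1,\dots$ for the boundary components. The class $10\lambda-\delta_0-2\sum_{i>0}\delta_i$ is nef [GKM], so extending the theorem to the whole nef cone would also settle the first question.
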